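\documentclass[12pt,letterpaper]{article}
\usepackage{latexsym,amssymb,amsmath}

\newcommand{\e}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\cyc}[1]{C_{#1}^{(k)}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bpf}[1][Proof.]{\smallskip\noindent{\it #1} }
\newcommand{\qed}{\nolinebreak\mbox{\hspace{5pt}\rule[-0.85pt]{3.9pt}{8.1pt}}}
\newcommand{\epf}{\qed\medskip}
\newcommand{\brm}{\smallskip\noindent{\bf Remark.} }

\begin{document}

\title{The Tur\'an Density of Long Tight Cycles\\ in Every Even Uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge2$ and $\e>0$. We prove that every large $k$-graph of order $n$ and edge density at least $\frac12+\e$ contains tight cycles of all lengths from a constant up to $\Omega(n)$. The threshold $\frac12$ is best possible for every even $k$. In particular, for even $k$ the Tur\'an density of the tight cycle $\cyc l$ tends to $\frac12$ as $l$ runs through the odd integers, and the family of all odd tight cycles has Tur\'an density exactly $\frac12$. For $k\ge4$ this was previously known only when $k=4$. The proof uses the anticommuting matrices from Huang's proof of the Sensitivity Conjecture.
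\end{abstract}

\section{Introduction}

For $l>k\ge2$, the \emph{tight cycle} $\cyc l$ is the $k$-graph on $\mathbb Z_l$ whose edges are the $l$ sets of $k$ consecutive vertices. We write $|G|$ for the number of edges of a $k$-graph $G$. Given a $k$-graph or a family of $k$-graphs $\mathcal F$, let $\ex(n,\mathcal F)$ be the largest number of edges in a $k$-graph on $[n]=\{1,\dots,n\}$ that has no subgraph from $\mathcal F$. The \emph{Tur\'an density} of $\mathcal F$ is
$$
\pi(\mathcal F)=\lim_{n\to\infty}\frac{\ex(n,\mathcal F)}{\binom nk}.
$$

Few non-degenerate Tur\'an problems have been solved for unbounded uniformity. The basic examples are Frankl's expanded triangle~\cite{frankl} for even $k$ and the expanded complete $2$-graphs, whose density was found by Mubayi~\cite{mubayi} and whose Tur\'an function for large $n$ was found by Pikhurko~\cite{pikhurko}. In these $k$-graphs the edges have small intersections. In a tight cycle consecutive edges share $k-1$ vertices, and the problem has been studied one uniformity at a time.

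If $k$ divides $l$, then $\cyc l$ is $k$-partite and $\pi(\cyc l)=0$ by a theorem of Erd\H os~\cite{erdos}. Odd cycles in $2$-graphs have Tur\'an density $\frac12$. Beyond this, the following is known.

\begin{theorem}[Kam\v cev, Letzter and Pokrovskiy~\cite{klp}; Sankar~\cite{sankar}]\label{th:known}
Let $l$ be sufficiently large. If $3\nmid l$, then $\pi(C_l^{(3)})=2\sqrt3-3$. If $4\nmid l$, then $\pi(C_l^{(4)})=\frac12$.\qed
\end{theorem}

The lower bound for $k=3$ comes from a construction of Mubayi and R\"odl~\cite{mr}. Bodn\'ar, Le\'on, Liu and Pikhurko~\cite{bllp} used flag algebras to extend the result for $k=3$ to all $l\ge7$ with $3\nmid l$. As far as we know, the limiting Tur\'an density of long tight cycles had not been determined for any $k\ge5$ and any non-zero residue of $l$ modulo $k$. For general $k$, Han, Lo and Sanhueza-Matamala~\cite{hls} showed that all long tight cycles are present under a much stronger hypothesis, namely that \emph{every} $(k-1)$-set lies in at least $(\frac12+o(1))n$ edges.

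We show that edge density above $\frac12$ is already enough, in every uniformity.

\begin{theorem}\label{th:main}
For every $k\ge2$ there is $K$ with the following property. For every $0<\e\le\frac12$ there are $c>0$ and $n_0$ such that each $k$-graph with $n\ge n_0$ vertices and at least $(\frac12+\e)\binom nk$ edges contains $\cyc l$ for every integer $l$ with
$$
K\e^{-1}\ln(1/\e)\le l\le cn.
$$
\end{theorem}

A parity construction shows that this is sharp, and we obtain the following.

\begin{theorem}\label{th:density}
Let $l>k\ge2$ and put $p=k/\gcd(k,l)$.
\begin{enumerate}
\item[(a)] If $p$ is even, then
$$
\frac12\le\pi(\cyc l)\le\frac12+O_k\Big(\frac{\ln l}{l}\Big).
$$
Every infinite family of such cycles, with $k$ fixed, has Tur\'an density exactly $\frac12$. If $k$ is fixed and $l=l(n)$ is such a length with $l\to\infty$ and $l=o(n)$, then $\ex(n,\cyc l)=(\frac12+o(1))\binom nk$.
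\item[(b)] If $p$ is odd, then
$$
\frac12-2\Big(\frac{\mathrm e}{4}\Big)^p\le\pi(\cyc l)\le\frac12+O_k\Big(\frac{\ln l}{l}\Big).
$$
\end{enumerate}
\end{theorem}

\brm Part~(a) covers all odd $l$ when $k$ is even, and all $l$ with $k\nmid l$ when $k$ is a power of $2$. In part~(b) the limit can be smaller than $\frac12$, as the case $k=3$ shows, but the deficit is exponentially small in $p$.\medskip

\brm For $k\in\{2,4\}$ the error term in part~(a) is zero once $l$ is large. We do not prove this for $k\ge6$: what we determine is the limit as $l\to\infty$.\medskip

\section{Symmetric Components}

Let $G$ be a $k$-graph on $[n]$. Let $\vec G\subset[n]^k$ be the set of all orderings of the edges of $G$, so that $|\vec G|=k!\,|G|$. Two $k$-tuples are \emph{adjacent} if they differ in exactly one coordinate. This makes $\vec G$ into a $2$-graph, and by a \emph{component} of $\vec G$ we mean a connected component of that $2$-graph. Permuting the $k$ coordinates preserves both $\vec G$ and adjacency, so it permutes the components. A component is \emph{symmetric} if it is fixed by all $k!$ permutations.

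For $k=2$, a symmetric component exists precisely when $G$ is not bipartite. The idea of studying tight cycles through the permutations that fix a component is taken from~\cite{klp} and~\cite{sankar}. The core of this paper is the following bound, which for $k=2$ says that a bipartite graph has at most $n^2/4$ edges.

\begin{theorem}\label{th:sym}
Let $n\ge k\ge2$. If a $k$-graph $G$ on $[n]$ has more than $\frac{n^k}{2\,k!}$ edges, then $\vec G$ has a symmetric component.
\end{theorem}

The proof starts from the dimension argument of Huang~\cite{huang}, whose matrices were interpreted as generators of a Clifford algebra by Karasev~\cite{karasev} and Mathews~\cite{mathews}. We let the coefficients of the generators vary over a sphere and show that a single component supports an eigenvector for \emph{all} choices of the coefficients. Keeping only two coefficients non-zero then shows that this component is fixed by any prescribed transposition. A related question in the discrete cube, on components that use every direction, was studied by Gopalan, Servedio, Tal and Wigderson~\cite{gstw}.

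We need a reflection of $\R^n$ whose eigenvectors all have large support. It is provided by the real Reed--Solomon code.

\begin{lemma}\label{lm:X}
For every $n\ge2$ there is a real symmetric $n\times n$ matrix $X$ with $X^2=I$ and the following property. If $w\in\R^n$ is non-zero and both $w$ and $Xw$ vanish outside a set $R\subset[n]$, then $|R|>n/2$.
\end{lemma}

\bpf Let $d=\lfloor n/2\rfloor$. Let $E\subset\R^n$ consist of the vectors $(g(1),\dots,g(n))$, where $g$ is a real polynomial of degree less than $d$. Let $X$ act as $I$ on $E$ and as $-I$ on $E^\perp$.

A non-zero vector in $E$ has at least $n-d+1>n/2$ non-zero entries. If $u\in E^\perp$ has at most $d$ non-zero entries, then by interpolation some vector of $E$ agrees with $u$ on the support of $u$. Its inner product with $u$ is $\|u\|^2$, so $u=0$. Hence a non-zero vector in $E^\perp$ has at least $d+1>n/2$ non-zero entries.

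Finally, the vectors $w+Xw\in E$ and $w-Xw\in E^\perp$ both vanish outside $R$, and at least one of them is non-zero.\epf

\bpf[Proof of Theorem~\ref{th:sym}.] Let $W=(\R^2)^{\otimes k}$. Put $Y=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $Z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and for $j\in[k]$ define
$$
\Gamma_j=Z^{\otimes(j-1)}\otimes Y\otimes I^{\otimes(k-j)}.
$$
These operators on $W$ are symmetric and have trace $0$. They satisfy $\Gamma_j^2=I$ and, since $YZ=-ZY$, also $\Gamma_i\Gamma_j=-\Gamma_j\Gamma_i$ for $i\ne j$.

Let $H=(\R^n)^{\otimes k}\otimes W$ be the Euclidean space of all functions $v:[n]^k\to W$. Take $X$ from Lemma~\ref{lm:X} and define operators $A_1,\dots,A_k$ on $H$ by
$$
(A_jv)(z)=\sum_{x\in[n]}X_{z_j,x}\,\Gamma_j\,v(z_1,\dots,z_{j-1},x,z_{j+1},\dots,z_k).
$$
In other words, $A_j$ acts as $X$ on the $j$-th factor $\R^n$ and as $\Gamma_j$ on $W$. Copies of $X$ acting on different factors commute. Hence the $A_j$ are symmetric, have trace $0$, square to $I$ and anticommute in pairs.

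Let $\mathbb S$ be the unit sphere in $\R^k$. For $\alpha\in\mathbb S$ put
$$
A(\alpha)=\alpha_1A_1+\dots+\alpha_kA_k.
$$
This operator is symmetric, has trace $0$ and satisfies $A(\alpha)^2=I$. Therefore its eigenvalues are $1$ and $-1$, each with multiplicity $\frac12\dim H$. In particular,
\begin{equation}\label{eq:top}
\langle v,A(\alpha)v\rangle=\|v\|^2\quad\mbox{if and only if}\quad A(\alpha)v=v.
\end{equation}

For a non-empty set $U\subset[n]^k$, let $H_U$ be the subspace of functions that vanish outside $U$. Let $A_U(\alpha)$ be the principal submatrix of $A(\alpha)$ corresponding to $H_U$, and put
$$
f_U(\alpha)=\det\big(I-A_U(\alpha)\big).
$$
This is a polynomial in $\alpha$. We claim that, for $\alpha\in\mathbb S$,
\begin{equation}\label{eq:det}
f_U(\alpha)=0\quad\mbox{if and only if}\quad A(\alpha)v=v\mbox{ for some non-zero }v\in H_U.
\end{equation}
The ``if'' part is clear. Conversely, if $v\in H_U$ satisfies $A_U(\alpha)v=v$, then $\langle v,A(\alpha)v\rangle=\|v\|^2$, and \eqref{eq:top} applies.

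By assumption $|\vec G|>n^k/2$, that is, $\dim H_{\vec G}>\frac12\dim H$. So, for every $\alpha\in\mathbb S$, the space $H_{\vec G}$ has a non-zero vector in common with the $1$-eigenspace of $A(\alpha)$. By \eqref{eq:det}, $f_{\vec G}$ vanishes on all of $\mathbb S$.

The matrix $A(\alpha)$ links two tuples only if they are equal or adjacent. Thus $A_{\vec G}(\alpha)$ is block diagonal, with one block for each component, and
$$
f_{\vec G}=\prod_U f_U,
$$
where $U$ runs over the components of $\vec G$. The zero sets of the finitely many polynomials $f_U$ are closed and cover $\mathbb S$, so one of them has non-empty interior in $\mathbb S$. Since $k\ge2$, the sphere is a connected real-analytic manifold. It follows that there is a component $U$ such that $f_U$ vanishes identically on $\mathbb S$. Let us show that this $U$ is symmetric.

Fix distinct $i,j\in[k]$. Apply \eqref{eq:det} with $\alpha_i=\alpha_j=1/\sqrt2$ and all other coefficients equal to $0$. We get a non-zero $v\in H_U$ with
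\begin{equation}\label{eq:plane}
(A_i+A_j)v=\sqrt2\,v.
\end{equation}
Fix the $k-2$ coordinates other than the $i$-th and the $j$-th so that $v$ does not vanish on all of the remaining $n^2$ tuples. We write $(x,y)$ for the one among these tuples that has $x$ in position $i$ and $y$ in position $j$. Let
$$
R=\{x: v(x,y)\ne0\mbox{ for some }y\},\qquad
S=\{y: v(x,y)\ne0\mbox{ for some }x\}.
$$

Let $x\notin R$. Then $v(x,y)=0$ for all $y$, and hence $(A_jv)(x,y)=0$ for all $y$. Now \eqref{eq:plane} gives $(A_iv)(x,y)=0$. As $\Gamma_i$ is invertible, we conclude that
$$
\sum_{x'\in[n]}X_{x,x'}\,v(x',y)=0\qquad\mbox{for all }x\notin R\mbox{ and all }y.
$$
Choose $y\in S$ and a coordinate of $W$ such that this coordinate of $v(\cdot,y)$ is a non-zero vector $w\in\R^n$. Both $w$ and $Xw$ vanish outside $R$, so $|R|>n/2$ by Lemma~\ref{lm:X}. In the same way, $|S|>n/2$.

Pick $x\in R\cap S$. Since $v\in H_U$, there are $y,y'$ with $(x,y)\in U$ and $(y',x)\in U$. The tuple $(y,x)$ belongs to $\vec G$ and is equal or adjacent to $(y',x)$, so it lies in $U$ too. Thus the transposition of coordinates $i$ and $j$ maps $U$ to a component that intersects $U$, that is, to $U$ itself. As $i$ and $j$ were arbitrary, $U$ is symmetric.\epf

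\section{From Components to Cycles}

A \emph{tight walk} in $G$ is a sequence of vertices, possibly with repetitions, in which every $k$ consecutive terms form an edge of $G$. We denote concatenation of sequences by juxtaposition. Observe that
\begin{equation}\label{eq:concat}
zz'\mbox{ is a tight walk whenever $z,z'\in\vec G$ are equal or adjacent.}
\end{equation}
Indeed, every $k$ consecutive terms of $zz'$ form the edge underlying $z$ or the edge underlying $z'$.

Theorem~\ref{th:sym} says nothing about the diameter of the symmetric component. As in~\cite{klp,sankar}, we delete a few edges to make the diameter bounded. We do this by the standard ball-growing procedure, see Awerbuch~\cite{awerbuch}.

\begin{lemma}\label{lm:walk}
For every $k\ge2$ there is $K_1$ such that the following holds for all $0<\e\le\frac12$ and $n\ge k$. Every $k$-graph $G$ on $[n]$ with $|G|\ge(\frac12+\e)\frac{n^k}{k!}$ has an edge $D$ with this property: for any two orderings $z,z'$ of $D$ and any integer $t\ge K_1\e^{-1}\ln(1/\e)$ there is a sequence $u$ of $t$ vertices such that $zuz'$ is a tight walk.
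\end{lemma}

\bpf Put
$$
\delta=\frac{\e}{k+2},\qquad r=k+\left\lceil\frac{k\ln(1/\delta)}{\ln(1+\delta)}\right\rceil,
$$
so that $r=O_k(\e^{-1}\ln(1/\e))$. Call two edges \emph{neighbors} if they share $k-1$ vertices. Start with $Q=G$ and repeat the following two steps until $Q$ is empty.
\begin{enumerate}
\item While some $(k-1)$-set lies in at least one but fewer than $\delta n$ edges of $Q$, delete these edges from $Q$.
\item If $Q$ is non-empty, pick an edge $D\in Q$. Let $B_s$ be the set of edges that can be reached from $D$ by at most $s$ moves between neighbors in $Q$. Choose $s\in[k,r]$ with $|B_{s+1}|\le(1+\delta)|B_s|$. Declare $B_s$ to be a \emph{cluster} with \emph{center} $D$, and remove $B_{s+1}$ from $Q$.
\end{enumerate}

Let us check that a suitable $s$ exists. Order $D$ and reselect its $k$ coordinates one after another, staying inside $\vec Q$. After Step~1 there are at least $\delta n$ choices each time. Hence $|B_k|\ge\delta^kn^k/k!$. If no $s$ were suitable, we would have $|B_{r+1}|>(1+\delta)^{r+1-k}\delta^kn^k/k!>n^k/k!$, which is impossible.

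Let $G'$ be the union of the clusters. Each $(k-1)$-set causes a deletion in Step~1 at most once, so at most $\delta n\binom n{k-1}\le k\delta\,n^k/k!$ edges are lost in this way. The sets $B_{s+1}\setminus B_s$ have at most $\delta|G|\le\delta\,n^k/k!$ edges in total. Since $(k+1)\delta<\e$, we have $|G'|>\frac{n^k}{2\,k!}$. By Theorem~\ref{th:sym}, $\vec{G'}$ has a symmetric component $U$.

Edges from different clusters are never neighbors, so all edges underlying $U$ lie in one cluster. Let $D$ be its center. A move between neighboring edges lifts to a move between adjacent tuples, starting from any ordering of the first edge. Hence every tuple of $U$ is within distance $r$, in $U$, from some ordering of $D$. As $U$ is symmetric, it contains all $k!$ orderings of $D$. A shortest path in $U$ has at most $2r+1$ tuples within distance $r$ from any given tuple. So the diameter of $U$ is less than $\Delta=k!\,(2r+1)$.

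Now let $z,z'$ be orderings of $D$ and let $t\ge k\Delta$. Write $t=qk+b$ with $0\le b<k$. The sequence $z\,z_1\dots z_b$ is a tight walk, and its last $k$ terms form an ordering $y^0$ of $D$. Since $q\ge\Delta$, there are tuples $y^1,\dots,y^q,y^{q+1}=z'$ in $U$ such that $y^a$ and $y^{a+1}$ are equal or adjacent for all $0\le a\le q$. By \eqref{eq:concat}, we can take $u=z_1\dots z_b\,y^1\dots y^q$. As $k\Delta=O_k(\e^{-1}\ln(1/\e))$, the lemma follows.\epf

A \emph{homomorphism} from a $k$-graph $F$ to a $k$-graph $G$ is a map $V(F)\to V(G)$ that sends every edge onto an edge. Taking $z'=z$ in Lemma~\ref{lm:walk} gives a homomorphism from $\cyc{t+k}$ to $G$. To pass from homomorphisms to copies we use the supersaturation argument of Erd\H os and Simonovits~\cite{es}, in the following form.

\begin{lemma}\label{lm:super}
Let $0<\e\le\frac12$. Let $F$ be a $k$-graph of order $h$ that has a homomorphism to every $k$-graph of any order $m\ge k$ with at least $(\frac12+\frac\e4)\frac{m^k}{k!}$ edges. Then there is $\gamma>0$ such that, for all large $n$, every $k$-graph $G$ on $[n]$ with $|G|\ge(\frac12+\e)\binom nk$ admits at least $\gamma n^h$ injective homomorphisms from $F$.
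\end{lemma}

\bpf Fix $m$ with $(\frac12+\frac\e2)\binom mk\ge(\frac12+\frac\e4)\frac{m^k}{k!}$. By averaging, at least an $\frac\e2$-fraction of the $m$-subsets of $[n]$ span at least $(\frac12+\frac\e2)\binom mk$ edges of $G$. There are only finitely many $k$-graphs on $[m]$. So there is a $k$-graph $J$ on $[m]$ such that $F$ has a homomorphism to $J$ and a uniformly random map $[m]\to[n]$ is a homomorphism from $J$ to $G$ with probability at least some $\beta=\beta(k,\e)>0$.

By Jensen's inequality, replacing one vertex of $J$ by $h$ copies of it leaves this probability at least $\beta^h$. Doing this for each of the $m$ vertices in turn, we obtain a blowup of $J$ that contains $F$, and the probability is at least $\beta^{h^m}$. Thus there are at least $\beta^{h^m}n^h$ homomorphisms from $F$ to $G$. Only $O(n^{h-1})$ of them are not injective.\epf

\bpf[Proof of Theorem~\ref{th:main}.] Let
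$$
l_0=2k+\big\lceil K_1(4/\e)\ln(4/\e)\big\rceil,
$$
and choose $K=K(k)$ so that $l_0\le K\e^{-1}\ln(1/\e)$ for all $0<\e\le\frac12$. By Lemma~\ref{lm:walk}, applied with $\e/4$, each of the $k$ cycles $\cyc h$ with $l_0\le h<l_0+k$ satisfies the assumption of Lemma~\ref{lm:super}. Let $\gamma>0$ be a constant that works for all of them, and put $c=\gamma/(3k)$.

Let $n$ be large, let $G$ be a $k$-graph on $[n]$ with $|G|\ge(\frac12+\e)\binom nk$, and let $l_0\le l\le cn$. Write $l=h+qk$ with $l_0\le h<l_0+k$ and $q\ge0$. At least $\gamma n^h$ sequences of $h$ distinct vertices, read cyclically, form a tight cycle in $G$. Hence there is a sequence $u$ of $h-k$ vertices such that the set
$$
P=\{x\in[n]^k: xu\mbox{ is one of these sequences}\}
$$
has at least $\gamma n^k$ elements. Note that $P\subset\vec G$ and that no tuple of $P$ uses a vertex of $u$.

A \emph{line} is a set of $n$ tuples obtained by fixing $k-1$ coordinates. While some line contains at least one but fewer than $\gamma n/(2k)$ elements of $P$, delete these elements. There are $kn^{k-1}$ lines, so a non-empty set $P'\subset P$ remains.

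Start with any $x^0\in P'$. Change its coordinates in the order $1,\dots,k,1,\dots,k,\dots$, staying inside $P'$ and always choosing a vertex that has not been used before. As $l<\gamma n/(2k)$, we can complete $q$ rounds of $k$ changes. Let $x^a$ be the tuple obtained after $a$ rounds. Any $k$ consecutive terms of $x^0x^1\dots x^q$ are the entries of a tuple visited in this process, so they form an edge.

Consider the cyclic sequence $x^0x^1\dots x^qu$ of $l$ distinct vertices. Since $u$ has at least $k$ terms, any $k$ cyclically consecutive terms that meet $u$ lie within $x^qu$ or within $ux^0$. They form an edge because $x^q,x^0\in P$. So $G$ contains $\cyc l$.\epf

\bpf[Proof of Theorem~\ref{th:density}.] The upper bounds on $\pi(\cyc l)$ follow from Theorem~\ref{th:main} with $\e=K'(\ln l)/l$ for a sufficiently large $K'=K'(k)$; they are trivial if this $\e$ exceeds $\frac12$. The upper bounds for infinite families and for $l=l(n)$ follow from Theorem~\ref{th:main} with an arbitrarily small fixed $\e$.

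The lower bounds use a known parity construction, cf.~\cite{frankl,hls,sankar}. For $V\subset[n]$, let $G_V$ consist of all $k$-sets $D$ such that $|D\cap V|$ is odd and not divisible by $p$. Suppose that $G_V$ contains a copy $C$ of $\cyc l$. The values of $|D\cap V|$ for consecutive edges of $C$ are odd and differ by at most $1$, so they are all equal to the same number $i$. Every vertex of $C$ lies in $k$ edges of $C$, so $il=k\,|V\cap V(C)|$. Thus $k$ divides $il$, which means that $p$ divides $i$. This is a contradiction, so $G_V$ is $\cyc l$-free.

If $|V|=\lfloor an\rfloor$ with $a$ fixed, then the edge density of $G_V$ tends to the probability that a binomial random variable $\xi$ with parameters $k$ and $a$ is odd and not divisible by $p$. We have
$$
\Pr(\xi\mbox{ is odd})=\frac{1-(1-2a)^k}2.
$$
If $p$ is even, take $a=\frac12$. The divisibility condition is then void, so $G_V$ has density $\frac12+o(1)$ and is the same $k$-graph for all such $l$. This proves (a). If $p$ is odd, take $a=p/(4k)$. Then $\Pr(\xi\ge p)\le\binom kpa^p\le(\mathrm e/4)^p$, so the limiting density is at least
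$$
\frac{1-\mathrm e^{-p/2}}2-\Big(\frac{\mathrm e}4\Big)^p\ge\frac12-2\Big(\frac{\mathrm e}4\Big)^p.
$$
This proves (b).\epf

\section{Concluding Remarks}

Lemma~\ref{lm:walk} applies to many $k$-graphs other than cycles. Let $F_0$ be a $k$-partite $k$-graph. Repeat the following any number of times: choose two ordered edges $z,z'$ of $F_0$ and a sequence $u$ of at least $l\ge k$ new vertices, and add the edges that make $zuz'$ a tight walk. Call the resulting $k$-graph \emph{$l$-stretched}.

\begin{theorem}\label{th:stretched}
Every $l$-stretched $k$-graph $F$ satisfies $\pi(F)\le\frac12+O_k((\ln l)/l)$, where the implicit constant does not depend on $F$. If, in addition, no set of vertices meets every edge of $F$ in an odd number of vertices, then $\pi(F)\ge\frac12$.
\end{theorem}

\bpf Let $0<\e\le\frac12$ satisfy $K_1(4/\e)\ln(4/\e)\le l$. Given a $k$-graph of order $m$ with at least $(\frac12+\frac\e4)\frac{m^k}{k!}$ edges, take the edge $D$ provided by Lemma~\ref{lm:walk}. Map the $k$ parts of $F_0$ to the $k$ vertices of $D$. Every ordered edge of $F_0$ goes to an ordering of $D$, so the map extends to each added walk. Now Lemma~\ref{lm:super} gives $\pi(F)\le\frac12+\e$, and we can take $\e=O_k((\ln l)/l)$ whenever the claimed bound is not trivial.

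For the second claim, take all $k$-sets that meet a fixed set of $\lfloor n/2\rfloor$ vertices in an odd number of vertices.\epf

When $p$ is even, every $(k-1)$-set lies in $(\frac12+o(1))n$ edges of the extremal construction. So Theorem~\ref{th:density}(a) also shows that, for each $1\le d\le k-1$, the minimum $d$-degree density that forces $\cyc l$ tends to $\frac12$. For $d=k-1$ this was proved, with no error term, in~\cite{hls}.

Two questions remain open.
\begin{enumerate}
\item Is $\pi(\cyc l)$ equal to $\frac12$ whenever $p$ is even and $l$ is large in terms of $k$? A natural route is the stability method, as used in~\cite{pikhurko,klp,sankar}. It would require a description of the $k$-graphs that have no symmetric component and almost attain the bound of Theorem~\ref{th:sym}. Our algebraic proof does not seem to give one.
\item What is the limit of $\pi(\cyc l)$ along a residue class modulo $k$ for which $p\ge3$ is odd? The answer is known only for $k=3$.
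\end{enumerate}

\end{document}
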